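\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ta}{\theta}
\newcommand{\ep}{\varepsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\ii}{\mathbf i}
\newcommand{\m}{\mathbf m}
\newcommand{\bb}{\mathbf b}
\newcommand{\vv}{\mathbf v}
\newcommand{\bt}{\mathbf t}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\im}{\operatorname{Im}}

\title[Algebraic limit shapes for elliptic weights]
{Algebraic limit shapes for nonintersecting\\
lattice paths with elliptic weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B20; Secondary 05A15, 14H50, 33E05, 60C05}

\keywords{nonintersecting lattice paths, lozenge tilings, elliptic weights,
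$q$-Racah weights, limit shapes, arctic curves}

\begin{document}

\begin{abstract}
We study nonintersecting lattice paths with elliptic weights in a large
polygon or, equivalently, elliptically weighted lozenge tilings.
For every tileable simple polygon we show that the limit shape is governed
by a real plane algebraic curve, and we bound its degree in terms of the
corners of the polygon. For the $q$-Racah weights this answers a question of
Borodin, Gorin and Rains. For the volume weight algebraicity is a theorem of
Kenyon and Okounkov. The proof starts from Schlosser's observation that the
Pascal recursion for elliptically weighted paths is the addition formula
for theta functions. That formula yields difference operators which preserve
the solutions of the recursion, and a dimension count forces a polynomial
relation among them.
\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Lattice paths and lozenge tilings}

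We work in the plane $x_1+x_2+x_3=0$, with area element $dx_1\,dx_2$.
The index $r$ is read modulo $3$, and $e_r$ is the $r$th unit vector. Put
\[
u_r=x_{r+1}-x_{r+2},\qquad \bt_r=e_{r+1}-e_{r+2}.
\]
For a mesh $\ep>0$, the lines $x_r\in\ep\mathbb Z$ cut the plane into
triangles. A {\em lozenge of type $r$} consists of two triangles with a
common edge parallel to $\bt_r$. In a tiling of a lattice polygon the
lozenges of types $1$ and $2$ form a family of nonintersecting lattice
paths, and this family determines the tiling.

The {\em level} of $\ii\in\mathbb Z^3$ is $n=-i_1-i_2-i_3$, and its
{\em position} is the point with coordinates $x_r=\ep(i_r+n/3)$.
The points of levels $1$ and $2$ sit at the centres of the triangles,
which we call black and white, respectively. A white triangle $\vv$ forms a
lozenge of type $r$ with $\vv+e_r$.

Given three functions $w_1,w_2,w_3$ of one variable, a lozenge of type $r$
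receives the weight $w_r(u_r)$. (The value of $u_r$ is the same at the
centres of its two triangles.) A tiling is chosen with probability
proportional to the product of the weights of its lozenges.
For a function $f$ on any level, define
\begin{equation}\label{K}
(Kf)(\ii)=\sum_{r=1}^3w_r(u_r)\,f(\ii+e_r),
\end{equation}
with $u_r$ evaluated at the position of $\ii$. Up to the sign $(-1)^{i_3}$,
the equation $Kf=0$ is the Pascal recursion for generating functions of
paths with step weights $w_1/w_3$ and $w_2/w_3$. We use the determinantal
enumeration of nonintersecting paths in the form due to Kasteleyn and
Kenyon (see \cite{Ke} and \cite{Go}).

\begin{theorem}\label{thk}
Consider a tileable simply connected region on which the weights are
positive. The restriction of $K$ to its black and white triangles is
invertible, and distinct lozenges $(\vv_1,\bb_1),\dots,(\vv_k,\bb_k)$ all
occur with probability
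\begin{equation}\label{det}
\prod_{j=1}^kK(\vv_j,\bb_j)\,\det_{1\le i,j\le k}K^{-1}(\bb_i,\vv_j).
\end{equation}
\end{theorem}

\subsection{Height functions and Gibbs measures}

Let $\N$ be the triangle of all $\rho=(\rho_1,\rho_2,\rho_3)$ with
$\rho_r\ge0$ and $\rho_1+\rho_2+\rho_3=1$. The {\em slope} $\rho^g$ of a
Lipschitz function $g$ is given by $\rho^g_r=\frac13+\partial_{\bt_r}g$.
We call $g$ {\em admissible} if $\rho^g\in\N$ almost everywhere.
The {\em height function} of a tiling is the continuous function, unique up
to a constant, which has $\rho_r=1$ on the lozenges of type $r$ and
$\rho_r=0$ on the others. Along a side of a polygon parallel to $\bt_r$,
the boundary values of the height function satisfy $\rho_r=0$. The entropy
\[
\sigma(\rho)=-\sum_{r=1}^3\int_0^{\rho_r}\log(2\sin\pi s)\,ds
\]
is continuous on $\N$, zero on $\partial\N$, and positive and strictly
concave in the interior.

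For $\rho$ in the interior of $\N$, let $\zeta=\zeta(\rho)$ be the point of
the upper half-plane for which the triangle with vertices $1,0,\zeta$ has
the respective angles $\pi\rho_1,\pi\rho_2,\pi\rho_3$.
For $m_1+m_2+m_3=1$ put
\begin{equation*}
G_\rho(\m)=\frac{(-1)^{m_3}}{(2\pi i)^2}
\oint_{|s|=|\zeta|}\oint_{|t|=|1-\zeta|}
\frac{s^{m_1-1}t^{m_2-1}}{s+t-1}\,dt\,ds.
\end{equation*}
Taking the residue in $t$ gives
\begin{equation}\label{beta}
G_\rho(\m)=\frac{(-1)^{m_3}}{2\pi i}\int_{\bar\zeta}^{\zeta}
s^{m_1-1}(1-s)^{m_2-1}\,ds\qquad(m_1,m_2\ge1).
\end{equation}
A probability measure on tilings of the plane is a {\em Gibbs measure} if,
given the tiling outside a bounded set, all completions are equally likely.

The next theorem collects three results on {\em unweighted} tilings.
Part (a) is due to Cohn, Kenyon and Propp~\cite{CKP}; see
\cite[Lectures 5--8]{Go} for lozenges. Part (b) is due to
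Sheffield~\cite[Ch.~6 and Thm.~9.1.1]{Sh}, with the explicit formula taken
from \cite{KOS}. Part (c) is due to De Silva and Savin~\cite[Thm.~4.1]{DS}.

\begin{theorem}\label{known}
(a) Suppose that tileable simply connected regions converge to a polygon
$U$, and that their boundary heights converge to the boundary values of an
admissible function $g$. The number of tilings whose height function is
within $\delta$ of $g$ is
$\exp\big(\ep^{-2}\big(\int_U\sigma(\rho^g)+o(1)\big)\big)$,
where first $\ep\to0$ and then $\delta\to0$.

(b) A translation invariant measure with lozenge proportions $\rho$ has
entropy at most $\sigma(\rho)$ per lozenge. For $\rho$ in the interior of
$\N$ there is exactly one ergodic translation invariant Gibbs measure
$\mu_\rho$ with these proportions. It is an extreme point of the set of all
Gibbs measures. Its lozenge probabilities are
$\det_{i,j}G_\rho(\bb_i-\vv_j)$.

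(c) Let $g$ maximize $\int\sigma(\rho^g)$ on a disc among the admissible
functions with given boundary values. If $\chi$ is continuous on $\N$ and
zero on $\partial\N$, then $\chi(\rho^g)$ agrees almost everywhere with a
continuous function on the open disc.
\end{theorem}

\subsection{Elliptic weights}

For $|p|<1$ and $\eta\ne0$ let
\[
\ta(x)=\prod_{k\ge0}(1-p^kx)(1-p^{k+1}/x),\qquad
[u]=e^{-\eta u/2}\,\ta(e^{\eta u}).
\]
The addition formula for theta functions \cite[p.~451, Example~5]{WW} can be
written as
\begin{equation}\label{add}
\sum_{r=1}^3[y_{r+1}-y_{r+2}]\,[y_r-c_1][y_r-c_2][y_r-c_3]=0,
\end{equation}
where $y_1+y_2+y_3=c_1+c_2+c_3$. By {\em elliptic weights} we mean
\begin{equation}\label{ell}
w_r(u)=\gamma_r\,e^{\lambda_ru}\,[u+a_r],\qquad
a_1+a_2+a_3=\lambda_1+\lambda_2+\lambda_3=0.
\end{equation}
The constants $\gamma_r$ and $\lambda_r$ do not affect the random tiling,
and serve to make the weights positive. Indeed, any two tilings of a
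polygon are connected by flips of three lozenges around a vertex, and a flip
multiplies the weight by
\begin{equation}\label{flip}
\prod_{r=1}^3\frac{w_r(u_r-\ep)}{w_r(u_r+\ep)}
=q^3\prod_{r=1}^3\frac{\ta(U_r/q)}{\ta(U_rq)},\qquad
q=e^{\eta\ep},\quad U_r=e^{\eta(u_r+a_r)},
\end{equation}
or by the reciprocal of this.

These weights go back to Schlosser~\cite{S}. The quotient
$w(n,m)/w(n,m-1)$ of his step weights is \eqref{flip} with
$(U_1,U_2,U_3)=(q^{1-n-2m}/a,\,bq^{2n+m-1},\,aq^{m-n}/b)$.
He chose them so that the Pascal recursion reduces to the addition formula,
and obtained product formulas for path generating functions.
Borodin, Gorin and Rains~\cite{BGR} found the same weights for tilings
and analysed the degenerate case of the {\em $q$-Racah weights},
\begin{equation}\label{racah}
w_1=w_2=1,\qquad w_3''=c\,w_3\quad(c\in\mathbb R).
\end{equation}
This family includes the uniform weight and the volume weight
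$w_3(u)=e^{\lambda u}$.

For the volume weight, Kenyon and Okounkov~\cite{KO} proved that limit
shapes of polygons are described by algebraic curves; see \cite{ADPZ} for
periodic weights. For the $q$-Racah weights, the limit shape should satisfy a
relation $Q=0$ between two explicit first integrals of its Euler--Lagrange
equation. Borodin, Gorin and Rains found that $Q$ is quadratic for the
hexagon. They asked whether $Q$ is algebraic for general
polygons \cite[end of Sec.~2.4]{BGR}. Later asymptotic results for these
weights concern hexagons \cite{DK,DDL} and trapezoids \cite{GH}, where
product formulas are available. For the elliptic weights, Betea~\cite{Be}
observed arctic curves in simulations and left their analysis open.

Here we answer the question of Borodin, Gorin and Rains affirmatively, for
the $q$-Racah and the elliptic weights alike. Section~\ref{secadd} contains
the statement and the algebraic part of the proof. In Section~\ref{seclim}
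we let the mesh tend to zero and obtain the curve. In Section~\ref{secdeg} we
locate the arctic boundary and bound the degree. Some remaining questions
are collected in Section~\ref{secfp}.

\section{The addition formula and the algebraic curve}\label{secadd}

In a general polygon the paths have to avoid obstacles, and no product
formula can be expected. What survives from Schlosser's argument is the
three-term relation behind the recursion. Let $w_1,w_2,w_3$ be real analytic
on $\mathbb R$. Let $V$ be the space of triples
$\phi=(\phi_1,\phi_2,\phi_3)$ of real analytic functions such that
\begin{equation}\label{fe}
w_1(u_1)\,\phi_1(x_1)+w_2(u_2)\,\phi_2(x_2)+w_3(u_3)\,\phi_3(x_3)=0
\end{equation}
throughout the plane. We say that the weights {\em have an addition
formula} if $\dim V\ge3$.

Real elliptic weights have one. To see this, write $a_r=b_{r+1}-b_{r+2}$
with $\sum b_r=0$. Since $\sum\lambda_r=0$, some linear form takes the value
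$2\lambda_r$ on each $\bt_r$. Subtracting it from $\lambda_ru_r$ leaves a
multiple $\nu_rx_r$ of $x_r$. By \eqref{add}, the triples
\[
\phi_r(x)=\gamma_r^{-1}e^{-\nu_rx}\prod_{j=1}^3[x+b_r-c_j],
\qquad c_1+c_2+c_3=0,
\]
solve \eqref{fe}. They span a complex space of dimension three, as do the
theta functions of order three, and we may take real and imaginary parts.

The weights \eqref{racah} have an addition formula as well. One solution is
$(1,-1,0)$. Two more come from $\phi_3''=c\phi_3$. In that case
$\partial_{x_1}\partial_{x_2}$ annihilates $w_3(x_1-x_2)\phi_3(-x_1-x_2)$,
which is therefore a function of $x_1$ plus a function of $x_2$.

We regard the elements of $V$ as real linear forms on the complex projective
plane $\mathbb P(V^*\otimes\mathbb C)$. Let $P_r(x)\in V^*$ be the
evaluation $\phi\mapsto\phi_r(x)$.

\begin{lemma}\label{geom}
Suppose that the weights have an addition formula and are positive at $\x$.
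Then $\dim V=3$, and $P_1(x_1)$, $P_2(x_2)$, $P_3(x_3)$ are distinct points
of a real line $\ell_\x$. This line has a unique equation $\phi^\x\in V$
with
\begin{equation}\label{norm}
\phi^\x_r(x_r)=0,\qquad w_r(u_r)\,(\phi^\x_r)'(x_r)=1\qquad(r=1,2,3).
\end{equation}
The map $\x\mapsto\ell_\x$ is a local diffeomorphism to the real dual plane.
\end{lemma}

\begin{proof}
Let $\phi\ne0$ satisfy $\phi_r(x_r)=0$ for all $r$. Let $k$ be the least of
the three orders of vanishing, and let $\alpha_r$ be the $k$th Taylor
coefficients. By \eqref{fe}, $\sum w_r\alpha_ry_r^k=0$ whenever
$\sum y_r=0$. This forces $k=1$ and
$w_1\alpha_1=w_2\alpha_2=w_3\alpha_3\ne0$. Hence the map
$\phi\mapsto(\phi_r(x_r))_r$ has a kernel of dimension at most one. Its
image lies in the plane orthogonal to $(w_1,w_2,w_3)$. As $\dim V\ge3$, the
kernel is a line and the image is this whole plane. This proves everything
except the last assertion. If $\ell_\x$ is stationary in a direction $\y$,
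then differentiating $\phi^\x_r(x_r)=0$ gives $(\phi^\x_r)'(x_r)\,y_r=0$,
so that $\y=0$.
\end{proof}

For $Z_1+Z_2+Z_3=0$ put $z_r=Z_r/w_r(u_r)$ and
\begin{equation}\label{Pi}
\Pi(\x,Z)=\frac{z_1P_2(x_2)-z_2P_1(x_1)}{w_3(u_3)}.
\end{equation}
This is a real projective parametrization of $\ell_\x$.

From now on $\Omega$ is a closed simple polygon with sides parallel to the
$\bt_r$. For a sequence $\ep\to0$ we are given tileable lattice polygons
$\Omega_\ep$ with the same angles as $\Omega$, whose corners converge to
those of $\Omega$. The height function $h_\ep$ of the random tiling is
normalized to vanish at a chosen corner. Its boundary values are
deterministic and converge.

An interior point $\x$ is {\em liquid} for an admissible function $h$ if $h$
is differentiable at $\x$ and $\rho^h(\x)\notin\partial\N$. We then write
\[
\Pi(\x)=\Pi\big(\x,(\zeta,1-\zeta,-1)\big),\qquad\zeta=\zeta(\rho^h(\x)).
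\]
This is a nonreal point of $\ell_\x$, and it determines the slope at $\x$.
For a reduced plane curve $Q$, let $Q^\vee$ be the set of lines that do not
meet $Q$ in exactly $\deg Q$ distinct points. This is a proper algebraic
subset of the dual plane, made up of the dual curve and the pencils through
the singular points of $Q$.

\begin{theorem}\label{main}
Suppose that the weights have an addition formula and are positive on
$\Omega$. Let $2d+2$ be the number of corners of $\Omega$ with interior
angle $2\pi/3$ or $4\pi/3$.

(a) The functions $h_\ep$ converge uniformly, in probability, to the unique
maximizer $h$ of
\[
\E(g)=\int_\Omega\Big(\sigma(\rho^g)+\sum_{r=1}^3\rho^g_r\log w_r(u_r)\Big)
\]
among the admissible functions with the limiting boundary values.

(b) There is a reduced real algebraic curve $Q$ of degree at most $d$ such
that $\Pi(\x)\in Q$ for every point $\x$ of the liquid region $L$ of $h$.

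(c) If $\x$ lies in the closure of $L$ and $\ell_\x\notin Q^\vee$, then $\x$
is an interior point of $L$ and $h$ is real analytic near $\x$. In
particular, $\ell_\x\in Q^\vee$ along the arctic boundary $\partial L$.
\end{theorem}

If $L$ is empty, $Q$ is understood to be empty as well.

\subsection{Immediate consequences}

Take the $q$-Racah weights with $w_3(u)$ a constant multiple of
$k^{1/2}\mathsf q^{u/2}-k^{-1/2}\mathsf q^{-u/2}$, and put
$X_r=\mathsf q^{x_r}$. In a suitable basis of $V\otimes\mathbb C$ we have
\[
P_1=(-kX_1,\,1,\,X_1^{-1}),\qquad P_2=(X_2,\,-1,\,-kX_2^{-1}),
\]
and $P_3$ is a constant multiple of $(X_3^{-1/2},0,X_3^{1/2})$.
Write $\x=(x,t-x,-t)$ and $z=\zeta/(\zeta-1)$. Then
$\Pi=[P_1+zP_2]=[\mathsf u:\mathsf v:1]$, where
\[
\mathsf u=\frac{z\,\mathsf q^{t}-k\,\mathsf q^{2x}}{1-zk\,\mathsf q^{2x-t}},
\qquad
\mathsf v=\frac{(1-z)\,\mathsf q^{x}}{1-zk\,\mathsf q^{2x-t}}.
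\]
These are the first integrals of \cite[Sec.~2.4]{BGR}, with
$k=\kappa^2\mathsf q^{-\mathsf S}$, and $z$ is their complex slope up to
conjugation. Thus Theorem~\ref{main}(b) says that $\mathsf u$ and
$\mathsf v$ satisfy a polynomial equation of degree at most $d$, which
answers their question.

For elliptic weights the points $P_r(x)$ lie on a plane cubic, and their
collinearity is its group law. The arctic boundary is then algebraic in
elliptic functions of the coordinates.

A polygon with $3d$ sides and all angles equal to $2\pi/3$ or $5\pi/3$ has
$2d+2$ angles of the first kind. Our bound is therefore the degree found in
\cite{KO} for generic polygons of this kind and the volume weight, so it
cannot be lowered in general. For a convex hexagon it equals $2$.

\subsection{Operators preserving the Pascal recursion}

For $\phi\in V$ define
\begin{equation}\label{D}
(D^{(r)}_\phi f)(\ii)=
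\frac{\phi_{r+2}(x_{r+2})\,f(\ii+e_{r+1})-\phi_{r+1}(x_{r+1})\,f(\ii+e_{r+2})}
{w_r(u_r)},
\end{equation}
with the coefficients evaluated at the position of $\ii$. The addition
formula \eqref{fe} gives
\begin{equation}\label{DD}
D^{(r)}_\phi f-D^{(r+1)}_\phi f=\frac{\phi_{r+2}}{w_rw_{r+1}}\,Kf.
\end{equation}
So the three operators agree on solutions of the recursion.

To iterate them we extend the polygon to the levels $1,\dots,n_0$. Here
$n_0$ is fixed and $\ep$ is sufficiently small. Near a side, the triangles of
$\Omega_\ep$ are described by one inequality, $i_r\le c$ or $i_r\ge c$. Near
a convex corner they satisfy both of two such inequalities, and near a reflex
corner at least one of them. Let $\widetilde S$ consist of the points of
levels $1,\dots,n_0$ that lie well inside $\Omega$, or lie near its boundary
and satisfy the same conditions with the same constants.

At each reflex corner of the form ``$i_r\le c$ or $i_s\ge c'$'', take the
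point $\mathbf j$ of level $3$ with $j_r=c$ and $j_s=c'-1$, and delete from
$\widetilde S$ all $\ii$ with $\ii\le\mathbf j$ componentwise. Call the
remaining set $S$, and let $S_n$ be its part of level $n$. Then $S_1$ and
$S_2$ are the black and white triangles of $\Omega_\ep$. Moreover,
\begin{equation}\label{convex}
\ii\in S,\quad \ii+e_a+e_b\in S,\quad a\ne b
\qquad\Longrightarrow\qquad\ii+e_a\in S.
\end{equation}
Indeed, away from the corners just mentioned, $\widetilde S$ is locally the
intersection of an upper and a lower set of $\mathbb Z^3$. At such a corner
\eqref{convex} can fail for $\widetilde S$ only if $i_r=c$ and $i_s=c'-1$,
and these points $\ii$ have been deleted. Deleting a lower set creates no
new failure.

Let $M_n$ be the space of real functions $f$ on level $n$ which vanish off
$S_n$ and satisfy $Kf=0$ on $S_{n+1}$.

\begin{lemma}\label{inter}
Let $f$ be supported on $S_n$, and suppose that the three functions
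$D^{(r)}_\phi f$ agree on $S_{n+1}$. Let $D_\phi f$ be their common value,
extended by zero. Then $D_\phi f\in M_{n+1}$. In particular, $D_\phi$ maps
$M_n$ to $M_{n+1}$.
\end{lemma}

\begin{proof}
Let $\ii\in S_{n+2}$ have position $\x$. We have
$(D_\phi f)(\ii+e_r)=(D^{(r)}_\phi f)(\ii+e_r)$ for each $r$, because both
sides vanish when $\ii+e_r\notin S$, by \eqref{convex}. With
$\psi_r=\phi_r(x_r-\ep/3)$ it follows that
\[
(KD_\phi f)(\ii)=\sum_{r=1}^3\big(\psi_{r+2}\,f(\ii+e_r+e_{r+1})
-\psi_{r+1}\,f(\ii+e_r+e_{r+2})\big)=0.
\]
The last assertion follows from \eqref{DD}.
\end{proof}

The lemma also applies to $f=K^{-1}(\cdot,\vv)$ and $\phi=\phi^\x$, where
$\x$ is the position of the white triangle $\vv$. Here $Kf$ vanishes on
$S_2$ except at $\vv$, and at $\vv$ the factor $\phi_{r+2}$ in \eqref{DD}
vanishes. Hence
\begin{equation}\label{F}
F_\vv:=D_{\phi^\x}K^{-1}(\cdot,\vv)\in M_2.
\end{equation}

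\begin{lemma}\label{dim}
If $\Omega$ has $N$ sides, then $\dim M_n\le6Nn$ for $n<n_0$.
\end{lemma}

\begin{proof}
View levels $n$ and $n+1$ as the black and white triangles of a triangular
lattice. A {\em row} is a connected strip of triangles on which one
coordinate $i_r$ is constant. The matrix of $K$ on a row is bidiagonal, with
kernel and cokernel of dimension at most one. Suppose that a row is attached
to the rest of a region only through its triangles of one colour, except
possibly at its two ends. After changing at most two entries, the matrix of
the region is block triangular with the row as one diagonal block. So adding
or removing this row changes the dimension of the kernel by at most $3$.

The region $(S_1\cup S_2)-(n-1)e_3$ is a translate of $\Omega_\ep$ carrying
positive weights. On it $K$ has zero kernel, by Theorem~\ref{thk}. We pass to
$\widetilde S_n\cup\widetilde S_{n+1}$ by raising the constant in each
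inequality for $i_3$ by one, $n-1$ times. Each step adds or removes a row of
the above kind along a side. Finally, each deleted set
$\{\ii\le\mathbf j\}$ meets the two levels in fewer than $n$ rows with $i_3$
constant. We remove these in increasing order of $i_3$. At each stage the
row is attached only through white triangles. In total there are at most
$2Nn$ steps.
\end{proof}

Fix a basis $\phi^1,\phi^2,\phi^3$ of $V$. For a form $R$ of degree $n$ in
this basis, let $\widehat R\colon M_2\to M_{n+2}$ be obtained by replacing
each monomial with the ordered product
$D_{\phi^1}^aD_{\phi^2}^bD_{\phi^3}^c$.

\begin{proposition}\label{ann}
Let $n=144N^2$. For all small $\ep$ there is a nonzero real form $R_\ep$ of
degree $n$ such that $\widehat R_\ep F_\vv=0$ for every white triangle $\vv$
of $\Omega_\ep$.
\end{proposition}

\begin{proof}
Take $n_0=n+3$. The forms of degree $n$ make up a space of dimension
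$(n+1)(n+2)/2$. By Lemma~\ref{dim}, $\operatorname{Hom}(M_2,M_{n+2})$ has
dimension at most $72N^2(n+2)$, which is smaller. So $\widehat R=0$ for some
$R\ne0$, and \eqref{F} applies.
\end{proof}

\begin{remark}
For the volume weight, the idea of letting difference operators act on the
kernels of $K$ in shifted polygons, and the linear growth of these kernels,
are due to Okounkov~\cite{O}. He regards the resulting module as a
quantization of the curve of \cite{KO}. Modules over elliptic noncommutative
planes are studied by Okounkov and Rains~\cite{OR}. Our task in the next two
sections is to turn an algebraic relation of this kind into a theorem about
the limit shape.
\end{remark}

\section{Passage to the limit}\label{seclim}

\subsection{The limit shape}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
The logarithm of the weight of a tiling with height function $g$ is
$\ep^{-2}\big(\int_\Omega\sum\rho_r^g\log w_r+o(1)\big)$. On admissible
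functions this integral is continuous under uniform convergence, and
$\int\sigma(\rho^g)$ is upper semicontinuous. The admissible functions with
given boundary values form a compact set. Covering it by finitely many small
balls and applying Theorem~\ref{known}(a), we see that $h_\ep$ concentrates
on the maximizers of $\E$.

Suppose that $h\ne h'$ are two maximizers. Their slopes differ on a set
$A\subset\{h\ne h'\}$ of positive measure. By concavity, $h_0=(h+h')/2$ is a
maximizer too, and almost everywhere on $A$ the two slopes lie on a common
side of $\N$. There the slope of $h_0$ lies on $\partial\N$ and is not a
vertex.

Let $\x\in A$ be a density point of $A$, and let $g$ be the pointwise median
of $h$, $h'$ and the constant $h_0(\x)$. Then $g$ is admissible, has the
right boundary values, and has slope $(\frac13,\frac13,\frac13)$ near $\x$.
The integrand of
\[
s^{-1}\big(\E(h_0+s(g-h_0))-\E(h_0)\big)
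\]
is bounded below uniformly in $0<s<1$, by concavity. Almost everywhere on
$A$ near $\x$ it tends to $+\infty$ as $s\to0$, since $\sigma$ grows like
$s\log(1/s)$ away from an open side of $\N$. By Fatou's lemma $h_0$ is not a
maximizer, a contradiction.
\end{proof}

\subsection{Local limits of the inverse matrix}

We need the local statistics only near one well-chosen triangle.

\begin{lemma}\label{local}
Let $\x\in L$ and $\rho=\rho^h(\x)$. There are white triangles $\vv_\ep$,
with positions tending to $\x$, such that the law of the tiling seen from
$\vv_\ep$ converges to $\mu_\rho$.
\end{lemma}

\begin{proof}
Take a lattice rhombus $T$ at $\x$ with side $\delta=k\ep$, where
$k\to\infty$. By part (a) and the differentiability of $h$ at $\x$, we can
let $\delta\to0$ so slowly that, with probability tending to one, $h_\ep$ is
within $o(\delta)$ of the tangent plane on $T$.

Condition on the lozenges not contained in $T$. By Theorem~\ref{known}(a),
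with probability tending to one the remaining region has
$\exp(k^2(\sigma(\rho)+o(1)))$ tilings. They all have the same number of
lozenges of each type, so the ratios of their weights are
$\exp O(\delta k^2)$. The Shannon entropy of the tiling in $T$ is therefore
at least $k^2(\sigma(\rho)-o(1))$.

For a uniformly random white triangle $\vv$ of $T$, the law of the tiling
seen from $\vv$ is a random probability measure. Let $\Xi$ be any
subsequential limit of its distribution. Since the weights are asymptotically
constant on $T$, the distribution $\Xi$ is carried by Gibbs measures. Its
barycentre $\bar\mu$ is a translation invariant Gibbs measure with
proportions $\rho$. By subadditivity and concavity of Shannon entropy,
$\bar\mu$ has entropy at least $\sigma(\rho)$ per lozenge.

Now use Theorem~\ref{known}(b). The entropy of $\bar\mu$ is the average of
the entropies of its ergodic components. As $\sigma$ is strictly concave at
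$\rho$, almost all of them have proportions $\rho$. Thus $\bar\mu=\mu_\rho$.
Since $\mu_\rho$ is extreme, $\Xi$ is the point mass at $\mu_\rho$. The lemma
follows.
\end{proof}

\begin{lemma}\label{kernel}
In the situation of Lemma~\ref{local}, let $w_r$ denote the weights at $\x$.
For every fixed $\m$ with $m_1+m_2+m_3=1$,
\begin{equation}\label{Klim}
K^{-1}(\vv_\ep+\m,\vv_\ep)\longrightarrow
w_1^{-m_1}w_2^{-m_2}w_3^{-m_3}\,G_\rho(\m).
\end{equation}
\end{lemma}

\begin{proof}
First, any finite part of a tiling of the plane has positive probability
under $\mu_\rho$. Indeed, a sample of $\mu_\rho$ has an asymptotically linear
height function with interior slope. Take the median of this function and the
smallest and largest extensions of the heights of the given part. This inserts
the part and changes only finitely many lozenges, so the Gibbs property
applies.

We prove \eqref{Klim} for all white triangles at a fixed offset from
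$\vv_\ep$, by induction on the distance $2k+1$ between the two triangles in
the honeycomb graph. For $k=0$ it is the convergence of a single lozenge
probability. In general, take a shortest path
$\vv_0,\bb_0,\vv_1,\dots,\vv_k,\bb_k$. By \eqref{det} and
Lemma~\ref{local}, the determinant $\det_{0\le i,j\le k}K^{-1}(\bb_i,\vv_j)$
converges to the determinant of the claimed limits. By induction, every entry
other than $K^{-1}(\bb_k,\vv_0)$ converges to its claimed limit. It thus
suffices to show that the cofactor of this entry has a nonzero limit.

Up to sign and weights, this cofactor is the probability of the lozenges
$(\vv_{j+1},\bb_j)$, $0\le j<k$. A shortest path is monotone in each
coordinate $i_r$. So the types of these lozenges are disjoint from the types
of the lozenges $(\vv_j,\bb_j)$, and one of the two families has a single
type. Hence the former lozenges either all have the same type or form a
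lattice path. In both cases they are part of a tiling of the plane.
\end{proof}

\subsection{The curve}

Normalize the forms $R_\ep$ of Proposition~\ref{ann} to have norm one, and
pass to a subsequence along which $R_\ep\to R\ne0$.

\begin{proposition}\label{alg}
We have $R(\Pi(\x))=0$ for every $\x\in L$.
\end{proposition}

\begin{proof}
Keep the notation of Lemma~\ref{kernel}. Put
$(z_1,z_2,z_3)=(\zeta/w_1,(1-\zeta)/w_2,-1/w_3)$ and
$z^\m=\prod z_r^{m_r}$. Let $m_1+m_2+m_3=0$ and $m_1,m_2\ge1$. We compute
$F_{\vv_\ep}(\vv_\ep+\m)$ from \eqref{D} with $r=3$. By \eqref{norm}, the
values of $\phi_1$ and $\phi_2$ occurring there are $\ep m_1/w_1+o(\ep)$ and
$\ep m_2/w_2+o(\ep)$. Hence \eqref{Klim} and \eqref{beta} give
\begin{align*}
\lim_{\ep\to0}\ep^{-1}F_{\vv_\ep}(\vv_\ep+\m)
&=\frac{m_2\,G_\rho(\m+e_1)-m_1\,G_\rho(\m+e_2)}
{w_1^{m_1+1}w_2^{m_2+1}w_3^{m_3+1}}\\
&=-\frac{\im z^\m}{\pi\,w_1w_2w_3}.
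\end{align*}
The second equality holds because the combined integrand is the derivative of
$-s^{m_1}(1-s)^{m_2}$.

At bounded offsets from $\vv_\ep$, the coefficients of $D^{(3)}_\phi$
converge to their values at $\x$. By \eqref{Pi}, the limiting operator
multiplies $z^\m$ by $\phi(\Pi(\x))$. It is real, and it only shifts by $e_1$
and $e_2$. So $\widehat R_\ep F_{\vv_\ep}=0$ becomes
\[
\im\big(R(\Pi(\x))\,z^\m\big)=0\qquad(m_1,m_2\ge1,\ m_1+m_2+m_3=-n).
\]
Since $z_1/z_3$ is not real, $R(\Pi(\x))=0$.
\end{proof}

Let $Q$ be the product of those distinct irreducible factors of $R$ over
$\mathbb R$ which vanish at $\Pi(\x)$ for a set of $\x\in L$ of positive
measure. Then $\Pi(\x)\in Q$ for almost every $\x\in L$.

A nonreal point lies on exactly one real line, and by Lemma~\ref{geom} a
given line equals $\ell_\x$ for only finitely many $\x\in\Omega$. So each
factor of $Q$ vanishes at infinitely many points of $\Pi(L)$, and $Q$
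contains no real line.

\section{The arctic boundary and the degree}\label{secdeg}

\subsection{Regularity}

So far the slope could jump between different branches of $Q$, or between a
branch and $\partial\N$. We exclude this by zooming in until the weights
become constant.

\begin{lemma}\label{blow}
Let $\chi$ be continuous on $\N$ and zero on $\partial\N$.

(a) If $\x\in L$, then the mean of $\chi(\rho^h)$ over the disc of radius
$\delta$ about $\x$ tends to $\chi(\rho^h(\x))$ as $\delta\to0$.

(b) If $\chi(\rho^h)\in\{0,1\}$ almost everywhere on a connected open subset
of $\Omega$, then $\chi(\rho^h)$ is almost everywhere constant there.
\end{lemma}

\begin{proof}
Take discs in $\Omega$ with centres $\x_k$ and radii $\delta_k\to0$. On the
unit disc put $g_k(\y)=(h(\x_k+\delta_k\y)-h(\x_k))/\delta_k$. Passing to a
subsequence, let $g_k\to g$ uniformly. We claim that $g$ maximizes
$\int\sigma$ for its boundary values, and that
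$\chi(\rho^{g_k})\to\chi(\rho^g)$ in measure.

Let $f$ be admissible with the boundary values of $g$. Let $g_k^-\le g_k^+$
be the extreme admissible extensions of the boundary values of $g_k$. They
converge uniformly to the extreme extensions $g^\pm$ for $g$, whose slopes
lie on $\partial\N$ almost everywhere. Let $f_k$ be the median of $g_k^-$,
$f$ and $g_k^+$. On each compact subset of $\{g^-<f<g^+\}$ we eventually have
$f_k=f$. Off this open set $\sigma(\rho^f)=0$ almost everywhere. Thus
$\liminf\int\sigma(\rho^{f_k})\ge\int\sigma(\rho^f)$.

The integrals $\int\rho_r$ depend only on the boundary values, and $\log w_r$
varies by $O(\delta_k)$ on the $k$th disc. So the maximality of $h$ gives
$\int\sigma(\rho^{g_k})\ge\int\sigma(\rho^{f_k})-O(\delta_k)$. Together with
upper semicontinuity this yields
\[
\int\sigma(\rho^g)\ge\limsup\int\sigma(\rho^{g_k})
\ge\liminf\int\sigma(\rho^{g_k})\ge\int\sigma(\rho^f).
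\]
So $g$ is a maximizer, and the choice $f=g$ shows that the entropies
converge. Consequently any Young measure of the sequence $\rho^{g_k}$ attains
equality in Jensen's inequality for $\sigma$ almost everywhere. It is
therefore a point mass where $\rho^g\notin\partial\N$, and it is carried by
$\partial\N$ elsewhere. This proves the claim.

For (a) take $\x_k=\x$, so that $g$ is linear with slope $\rho^h(\x)$.
If (b) fails, move a small disc along a path between density points of the
two level sets. We find arbitrarily small discs on which $\chi(\rho^h)$ has
mean $\frac12$. For the resulting $g$, the function $\chi(\rho^g)$ has values
in $\{0,1\}$ and mean $\frac12$. This contradicts Theorem~\ref{known}(c).
\end{proof}

By Lemma~\ref{blow}(a), every $\x\in L$ is a limit of liquid points $\x_k$
with $\Pi(\x_k)\in Q$ and $\Pi(\x_k)\to\Pi(\x)$. Hence $\Pi(\x)\in Q$ for
{\em every} $\x\in L$.

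Call a nonreal point $\xi\in Q$ {\em regular} if $Q$ is smooth at $\xi$ and
transversal there to the real line through $\xi$. A real line tangent at
$\xi$ is also tangent at $\bar\xi$. Since $Q$ has finitely many singular
points and bitangents, all but finitely many of its nonreal points are
regular.

\begin{lemma}\label{rigid}
Let $\x_k\in L$ converge to $\x\in\Omega$, and suppose that $\Pi(\x_k)$
converges to a regular point $\xi$. Then $\x$ has a neighbourhood in the plane
which is contained in $L$, on which $h$ is real analytic, and which $\Pi$ maps
diffeomorphically onto a neighbourhood of $\xi$ in $Q$.
\end{lemma}

\begin{proof}
For $\y$ near $\x$, the line $\ell_\y$ meets $Q$ in exactly one point
$\xi(\y)$ near $\xi$. The map $\y\mapsto\xi(\y)$ is analytic. It is a local
diffeomorphism to $Q$, since $\ell_\y$ is recovered as the line through
$\xi(\y)$ and its conjugate. Let $\rho^*(\y)$ be the interior slope that
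corresponds to $\xi(\y)$.

Choose $\chi$ equal to $1$ near $\rho^*(\x)$ and supported in a sufficiently
small neighbourhood of it. Let $U$ be the intersection of the interior of
$\Omega$ with a small disc about $\x$. It is connected. At almost every
$\y\in U$, either $\rho^h(\y)=\rho^*(\y)$ and $\chi(\rho^h(\y))=1$, or
$\chi(\rho^h(\y))=0$. By Lemma~\ref{blow}(a) at $\x_k$, the first case has
positive measure. By Lemma~\ref{blow}(b) it holds almost everywhere. So $h$
is analytic on $U$, with slope $\rho^*$.

If $\x$ were on a side parallel to $\bt_r$, the boundary values of $h$ near
$\x$ would have $\rho_r=\rho_r^*>0$. They have $\rho_r=0$, so $\x$ is an
interior point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Take $\x_k\in L$ with $\x_k\to\x$ and $\Pi(\x_k)\to\xi$. Since
$\ell_\x\notin Q^\vee$, the point $\xi$ is a simple intersection of $\ell_\x$
and $Q$. It is not real, for otherwise the two intersection points
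$\Pi(\x_k)$ and $\overline{\Pi(\x_k)}$ would merge at $\xi$. So $\xi$ is
regular, and Lemma~\ref{rigid} applies.
\end{proof}

\begin{lemma}\label{onto}
Every regular point of $Q$ belongs to $\Pi(L)$ or to its complex conjugate.
\end{lemma}

\begin{proof}
By Lemma~\ref{rigid}, the regular points with this property form an open and
closed subset of the set of all regular points. This subset is invariant
under conjugation, and it meets every real irreducible factor of $Q$. The
normalization of such a factor, modulo conjugation, is a connected surface,
possibly with boundary. It stays connected when the boundary and finitely
many points are removed. So the regular points of the factor are connected
modulo conjugation.
\end{proof}

\subsection{Product solutions and the degree}

Every complex solution $\phi$ of \eqref{fe} gives a product
$\prod_r\prod_j\phi_r(x_r+j\ep)$ which solves the Pascal recursion.
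Schlosser's elliptic binomial coefficients are products of this kind, up to
a change of gauge. Their macroscopic counterparts are explicit maximizers of
$\E$, and we compare $h$ with them.

Choose a real point $o$ which lies neither on $Q$ nor on the arcs
$\{P_r(x_r):\x\in\Omega\}$. Let $\Lambda$ be a nonreal line through $o$ that
meets $Q$ transversally in $\deg Q$ regular points; all but finitely many
nonreal lines through $o$ will do. Let $\phi\in V\otimes\mathbb C$ be an
equation of $\Lambda$. The numbers
\[
Z_r(\x)=w_r(u_r)\,\phi_r(x_r)
\]
are nonzero, since $o$ is the only real point of $\Lambda$. They add up to
zero, so they are the sides of a triangle. Let $\pi\rho^\phi_r(\x)$ be the
angle opposite $Z_r$. By \eqref{Pi}, the point $\Pi(\x,Z(\x))$ is
$\ell_\x\cap\Lambda$. Hence the triangle degenerates only on the smooth curve
$\{\x:o\in\ell_\x\}$.

Off this curve, the $1$-form with the values $\rho_r^\phi-\frac13$ on the
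$\bt_r$ is locally $\pm\pi^{-1}\sum\arg\phi_r(x_r)\,dx_r$ plus a constant
form. It is continuous everywhere, hence closed. So there is an admissible
$C^1$ function $g$ on $\Omega$ with $\rho^g=\rho^\phi$. Put $v=h-g$.

\begin{lemma}\label{maxp}
For every $c\in\mathbb R$, each component of $\{v>c\}$ and of $\{v<c\}$ meets
$\partial\Omega$.
\end{lemma}

\begin{proof}
Let $f\ne g$ be admissible, with $f=g$ on $\partial\Omega$. The lengths
$|Z_r|$ are proportional to $\sin\pi\rho^g_r$. The tangent plane inequality
for $\sigma$ is strict at interior points, so
\begin{align*}
\E(f)-\E(g)&<\int_\Omega\sum_r(\rho^f_r-\rho^g_r)(\log w_r-\log|Z_r|)\\
&=-\sum_r\int_\Omega\partial_{\bt_r}(f-g)\,\log|\phi_r(x_r)|=0.
\end{align*}
The last integrals vanish because $x_r$ is constant in the direction $\bt_r$.

Suppose that a component $U$ misses $\partial\Omega$. On $U$ replace $h$ by
$g+c$ and $g$ by $h-c$. The sum $\E(h)+\E(g)$ is unchanged. But $\E(h)$
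cannot increase, and $\E(g)$ strictly decreases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
It remains to show that $\deg Q\le d$. By Lemma~\ref{onto}, each
$\xi\in Q\cap\Lambda$ equals $\Pi(\x)$ or its conjugate for some $\x\in L$.
Since $\xi=\ell_\x\cap\Lambda$, different $\xi$ give different $\x$, and
$\rho^h(\x)=\rho^g(\x)$. Thus $\x$ is a critical point of $v$, and $v$ is
analytic near it.

This critical point is nondegenerate. Indeed, let $\xi(\y)$ be the point of
$Q\cap\ell_\y$ near $\xi$. By Lemma~\ref{rigid} and transversality,
$\y\mapsto\phi(\xi(\y))$ is a local diffeomorphism to $\mathbb C$ that
vanishes at $\x$. Up to conjugation and a smooth nonzero factor, it equals
$\zeta(\rho^h(\y))-\zeta(\rho^g(\y))$. Hence $\rho^h-\rho^g$ has invertible
derivative at $\x$. By Lemma~\ref{maxp}, $\x$ is not a local extremum. So $v$
has at least $\deg Q$ nondegenerate saddle points.

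We count saddles as one does classically for harmonic functions. On a side
parallel to $\bt_r$ we have $\partial_{\bt_r}v=-\rho^g_r\le0$. Orient each
side by its vector $\bt_r$. Going around $\partial\Omega$, this orientation
reverses exactly at the corners with angle $2\pi/3$ or $4\pi/3$. Hence there
are $d+1$ corners, which we call {\em peaks}, such that from any boundary
point a peak can be reached along $\partial\Omega$ without decreasing $v$.
By Lemma~\ref{maxp}, every component of $\{v>c\}$ contains a peak.

Through each saddle $\x$ draw a short segment joining its two ascending
sectors, and continue both ends to peaks within $\{v>v(\x)\}$. This defines a
multigraph on the $d+1$ peaks, with one edge for each saddle. If there are
more than $d$ saddles, it contains a cycle, possibly a loop. Let $\x$ be a
saddle on the cycle with the least value $c=v(\x)$. The cycle is a closed
curve in $\{v\ge c\}$ that passes through $\x$ exactly once. Its winding
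numbers around points near $\x$ in the two descending sectors therefore
differ by one. By Lemma~\ref{maxp}, however, both sectors are joined within
$\{v<c\}$ to $\partial\Omega$, and hence to the exterior of $\Omega$. So both
winding numbers are zero, a contradiction.
\end{proof}

\section{Future perspectives}\label{secfp}

\subsection{Identifying the curve}
For the volume weight and generic polygons, Kenyon and Okounkov also
characterize the arctic boundary as an inscribed rational curve.
Theorem~\ref{main} does not include such a characterization. The map
$\x\mapsto\ell_\x$ sends a side $x_r=c$ into the pencil of lines through
$P_r(c)$. We expect that, generically, $Q$ is rational and passes through all
these points.

\subsection{Fluctuations}
Lemmas~\ref{rigid} and \ref{onto} give the liquid region a complex structure
coming from $Q$. The fluctuations of the height function should converge to
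the Gaussian free field in this structure. For the $q$-Racah weights Gaussian
free field fluctuations are known in hexagons and trapezoids \cite{DDL,GH}.
A proof for general polygons would need much more precise information on
$K^{-1}$ than Lemma~\ref{kernel} provides.

\begin{thebibliography}{99}

\bibitem{ADPZ} K.~Astala, E.~Duse, I.~Prause and X.~Zhong,
{\em Dimer models and conformal structures}, arXiv:2004.02599.

\bibitem{Be} D.~Betea,
{\em Elliptically distributed lozenge tilings of a hexagon},
SIGMA {\bf 14} (2018), 032.

\bibitem{BGR} A.~Borodin, V.~Gorin and E.~M.~Rains,
{\em $q$-Distributions on boxed plane partitions},
Selecta Math.\ (N.S.) {\bf 16} (2010), 731--789.

\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp,
{\em A variational principle for domino tilings},
J.\ Amer.\ Math.\ Soc.\ {\bf 14} (2001), 297--346.

\bibitem{DS} D.~De Silva and O.~Savin,
{\em Minimizers of convex functionals arising in random surfaces},
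Duke Math.\ J.\ {\bf 151} (2010), 487--532.

\bibitem{DK} E.~Dimitrov and A.~Knizel,
{\em Log-gases on quadratic lattices via discrete loop equations and
$q$-boxed plane partitions}, J.\ Funct.\ Anal.\ {\bf 276} (2019), 3067--3169.

\bibitem{DDL} M.~Duits, E.~Duse and W.~Liu,
{\em Lozenge tilings of a hexagon and $q$-Racah ensembles}, arXiv:2311.13407.

\bibitem{Go} V.~Gorin, {\em Lectures on random lozenge tilings},
Cambridge University Press, 2021.

\bibitem{GH} V.~Gorin and J.~Huang, {\em Dynamical loop equation},
Ann.\ Probab.\ {\bf 52} (2024), 1758--1863.

\bibitem{Ke} R.~Kenyon, {\em Local statistics of lattice dimers},
Ann.\ Inst.\ H.~Poincar\'e Probab.\ Statist.\ {\bf 33} (1997), 591--618.

\bibitem{KO} R.~Kenyon and A.~Okounkov,
{\em Limit shapes and the complex Burgers equation},
Acta Math.\ {\bf 199} (2007), 263--302.

\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield,
{\em Dimers and amoebae}, Ann.\ of Math.\ (2) {\bf 163} (2006), 1019--1056.

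\bibitem{O} A.~Okounkov,
{\em Noncommutative geometry of random surfaces}, arXiv:0907.2322.

\bibitem{OR} A.~Okounkov and E.~Rains,
{\em Noncommutative geometry and Painlev\'e equations},
Algebra Number Theory {\bf 9} (2015), 1363--1400.

\bibitem{S} M.~Schlosser,
{\em Elliptic enumeration of nonintersecting lattice paths},
J.\ Combin.\ Theory Ser.\ A {\bf 114} (2007), 505--521.

\bibitem{Sh} S.~Sheffield, {\em Random surfaces},
Ast\'erisque {\bf 304} (2005).

\bibitem{WW} E.~T.~Whittaker and G.~N.~Watson,
{\em A course of modern analysis}, 4th ed., Cambridge University Press, 1927.

\end{thebibliography}

\end{document}
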